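\documentclass[10pt]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{thma*}{Theorem A}
\newtheorem*{thmb*}{Theorem B}
\newtheorem*{thmc*}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Totally geodesic hypersurfaces and product rigidity]{Totally Geodesic Hypersurfaces and Product Rigidity in Nonpositive Curvature}
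\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed smooth manifolds of nonpositive curvature that contain infinitely many non-parallel closed totally geodesic hypersurfaces. We show that the universal cover either splits off a real hyperbolic space on which the deck group acts arithmetically, or contains a convex region that is the product of a complete manifold and a surface. In particular, if the fundamental group does not contain $\Z^2$, then the manifold is arithmetic and hyperbolic. The starting point is the warped product rigidity of the equation $\Hess w=wq$.
\end{abstract}

\maketitle

\section*{Introduction}

For a Riemannian manifold $L$ with a symmetric two-tensor $q$, put
\[
W(L;q)=\{w\in C^\infty(L):\Hess w=wq\}.
\]
He, Petersen and Wylie \cite{HPW} proved that a complete simply connected $L$ with $\dim W(L;q)\geq2$ is a warped product whose fiber is a space form. They were motivated by Einstein metrics, but they also observed that solutions vanish along totally geodesic hypersurfaces. This connection runs in both directions. If $L$ is itself a totally geodesic hypersurface with unit normal $\nu$, and $q=-R(\cdot,\nu,\nu,\cdot)$, then $W(L;q)$ is the space of infinitesimal deformations of $L$ through totally geodesic hypersurfaces. We use this to find out what infinitely many such hypersurfaces force on the ambient manifold.

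For hyperbolic manifolds the answer is arithmeticity, by Bader, Fisher, Miller and Stover \cite{BFMS} and, in dimension three, Margulis and Mohammadi \cite{MM}. Filip, Fisher and Lowe \cite{FFL} showed that a closed \emph{real analytic} manifold of \emph{negative} curvature and dimension at least three with infinitely many closed totally geodesic hypersurfaces is hyperbolic. In the remarks following their Theorem 1 they ask about smooth metrics and about nonpositive curvature. They announce work on the analytic rank one case, and point out that the statement is false for smooth metrics of rank one. We treat all smooth metrics of nonpositive curvature and identify the source of this failure.

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\geq3$ with $\sec\leq0$. Its universal cover is $X$ and its deck group is $\Gamma$. Closed totally geodesic hypersurfaces are connected and immersed, and we identify two of them if they have the same image. They are \emph{parallel} if they have lifts at constant distance. Two structures produce infinitely many that are not parallel.

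\begin{defn*}
We say that $M$ has an \emph{arithmetic factor} if $X=B\times H^k$, where $H^k$ has constant negative curvature and $k\geq3$, and a finite index subgroup of $\Gamma$ preserves the splitting and projects onto an arithmetic lattice in $\Iso(H^k)$. The factor $B$ may be a point.
\end{defn*}

\begin{defn*}
A \emph{product region} is a closed convex subset of $X$ isometric to $N\times S$, where $N$ is a complete manifold of dimension $n-2$ and $S$ is a surface, possibly with boundary, that contains a complete geodesic.
\end{defn*}

Our main result is that one of them is always present.

\begin{thma*}
Suppose that $M$ contains infinitely many pairwise non-parallel closed totally geodesic hypersurfaces. Then either
\begin{enumerate}
\item $M$ has an arithmetic factor, or
\item $X$ contains a product region, and $\Gamma$ contains $\Z^2$.
\end{enumerate}
\end{thma*}

\begin{rem*}
Both cases occur, and in case (2) $X$ need not split, see Examples \ref{ex:arith} and \ref{ex:graph}. We do not claim that (1) or (2) alone is sufficient for the existence of infinitely many hypersurfaces.
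\end{rem*}

Theorem A gives a finiteness theorem under a purely topological hypothesis.

\begin{thmb*}
If $\pi_1(M)$ does not contain $\Z^2$, then either $M$ is an arithmetic hyperbolic manifold up to scale, or its closed totally geodesic hypersurfaces fall into finitely many parallel classes.
\end{thmb*}

It also gives one under a purely local hypothesis.

\begin{thmc*}
If no nonempty open subset of $M$ is a nontrivial Riemannian product, then either $M$ is an arithmetic hyperbolic manifold up to scale, or it has only finitely many closed totally geodesic hypersurfaces.
\end{thmc*}

\begin{rem*}
Theorem C applies when the curvature is negative on a dense set. It also applies to analytic metrics with irreducible universal cover, in particular to analytic metrics of rank one. Theorem B does not assume that $X$ is free of flat planes; the subgroup $\Z^2$ is constructed in the proof.
\end{rem*}

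\begin{rem*}
For disjoint embedded hypersurfaces, finiteness theorems are due to Zeghib \cite{Zeghib} in negative curvature and to Leeb and Scott \cite{LS} in nonpositive curvature. Our treatment of non-crossing hypersurfaces is in the same spirit, and is related to Schroeder's work on flats of codimension one \cite{Schroeder}. We also adapt Margulis' use of minimal sets for horospherical flows \cite{Margulis}, the averaging inequalities of Eskin and Margulis \cite{EM}, and Thurston's proof of his stability theorem \cite{Thurston}. Lemma \ref{lem:convexsets} is of a type familiar from \cite{AB,CM}. We do not use the analytic methods of \cite{FFL}.
\end{rem*}

Section 1 contains notation and examples. In Section 2 we take a limit of the hypersurfaces and use \cite{HPW} to show that almost every limit hypersurface has $q=0$ or splits off a factor that carries $q$. In Section 3 we study hypersurfaces that are asymptotic along such a factor. Factors of dimension at least two lead to case (1) in Section 4. The remaining possibilities, which arise only in the presence of zero curvature, lead to case (2) in Sections 5 and 6. The three theorems are proved in Section 7.

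\section{Basic Properties and Examples}

We use the following facts about $X$, see \cite{BGS,BH}. A convex function that is bounded on a complete connected totally geodesic submanifold is constant there. If the distance to a closed convex set has the constant value $d$ on a convex set $K$, then the segments from $K$ to the nearest points sweep out a convex set $K\times[0,d]$. For a complete connected totally geodesic submanifold $N$, the union $P(N)$ of all parallel copies of $N$ is closed and convex, and it splits as a product with $N$ as one factor.

A \emph{wall} is a complete connected totally geodesic hypersurface $L\subset X$ together with a unit normal field $\nu_L$. The signed distance $s_L$ is smooth and $|s_L|$ is convex. We topologize walls by locally uniform convergence of $s_L$. This implies smooth convergence, and the walls that meet a given compact set form a compact set. Let $\Gamma_L$ be the stabilizer of $L$. The wall is \emph{periodic} if $L/\Gamma_L$ is compact, or equivalently if the orbit $\Gamma L$ is locally finite.

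An \emph{invariant set} is a nonempty closed $\Gamma$-invariant set of walls. Each contains a minimal one. The phrase \emph{after translating} means that we apply elements of $\Gamma$ and pass to a convergent subsequence.

Note that if a wall splits as $L=N\times\R$ and $P(N)$ has a point outside $L$, then $P(N)$ is a product region.

The Hessian of $s_L$ solves the Riccati equation along the geodesics normal to $L$, with initial value zero. Hence
\begin{equation}\label{eq:riccati}
\Hess s_L=s_L\,Q(s_L,\nabla s_L),
\end{equation}
where $Q(t,v)\geq0$ is a quadratic form that depends smoothly and $\Gamma$-equivariantly on $t\in\R$ and the unit vector $v$, but not on $L$. Moreover $Q(0,v)=-R(\cdot,v,v,\cdot)$. We write
\[
q_L=Q(0,\nu_L)|_{TL}\geq0,\qquad W(L)=W(L;q_L).
\]
For two walls and $x\in X$ put
\[
\|L'-L\|_x=|s_{L'}-s_L|(x)+|\nabla s_{L'}-\nabla s_L|(x).
\]
This vanishes only if $L'=L$.

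\begin{lem}\label{lem:secant}
Let $L'_m\neq L''_m$ be walls that both converge to $L$, and let $x_m\to x\in L$. Then a subsequence of
\[
h_m=\frac{s_{L''_m}-s_{L'_m}}{\|L''_m-L'_m\|_{x_m}}
\]
converges in $C^1_{\mathrm{loc}}(X)$. The limit has zero normal derivative along $L$, and restricts to a nonzero element of $W(L)$.
\end{lem}

\begin{proof}
Write $s',s''$ for the two signed distances and $Q',Q''$ for the corresponding forms in \eqref{eq:riccati}. Then
\[
\Hess(s''-s')=(s''-s')Q''+s'(Q''-Q').
\]
Thus $|\Hess h_m|\leq C(|h_m|+|\nabla h_m|)$ on compact sets, and Gronwall's inequality gives a limit $h$. Since $s'\to0$ on $L$, we have $h|_L\in W(L)$. The vector $\nabla h_m$ is orthogonal to $\nabla s'+\nabla s''$, which tends to $2\nu_L$ on $L$. So $\nabla h$ is tangent to $L$, and $|h|+|\nabla h|=1$ at $x$ shows that $h|_L\neq0$.
\end{proof}

\begin{lem}\label{lem:euclid}
Let $B\times E$ be a simply connected complete manifold of nonpositive curvature with Euclidean de Rham factor $E$. If the normal of a complete connected totally geodesic hypersurface has a nonzero $E$-component at some point, then the hypersurface is $B\times E'$ for a hyperplane $E'\subset E$.
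\end{lem}

\begin{proof}
Some parallel field $v$ tangent to $E$ has a constant nonzero inner product with the normal. Projection along $v$ is therefore a covering of $B\times v^\perp$ by the hypersurface. So the hypersurface is the graph of a function with zero Hessian. Such a function is constant on $B$.
\end{proof}

\begin{lem}\label{lem:volume}
The periodic walls with $\vol(L/\Gamma_L)\leq V$ fall into finitely many classes up to translation and parallelism.
\end{lem}

\begin{proof}
The injectivity radius of $L/\Gamma_L$ is at least that of $M$, so its diameter is bounded. Translate $L$ so that it meets a fixed compact set. Then $\Gamma_L$ is generated by elements of a fixed finite subset of $\Gamma$. Two periodic walls with the same stabilizer are at bounded distance, hence parallel.
\end{proof}

\begin{example}\label{ex:arith}
A closed arithmetic hyperbolic manifold of dimension at least three that contains one closed totally geodesic hypersurface contains infinitely many, since its commensurator is dense. The same holds for its product with any closed manifold of nonpositive curvature.
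\end{example}

\begin{example}\label{ex:graph}
Take a once punctured torus $\Sigma$ whose metric has negative curvature except on a flat collar of its geodesic boundary of length one. Glue two copies of $\Sigma\times\R/\Z$ by interchanging the two circle factors of the boundary \cite{Gromov}. The result has rank one. Every closed geodesic $c\subset\Sigma$ gives a totally geodesic torus $c\times\R/\Z$.
\end{example}

\section{The Structure of Limit Walls}

From now on until Section 7 we fix periodic walls $L_i$ with $v_i=\vol(L_i/\Gamma_{L_i})\to\infty$. Let $\mu_i$ be $1/v_i$ times the counting measure on $\Gamma L_i$. Choose $\chi\in C_c^\infty(X)$ with $\chi\geq0$ and $\sum_{\gamma\in\Gamma}\chi\circ\gamma=1$. Then
\[
\int\Big(\int_L\chi\Big)\,d\mu_i(L)=1.
\]
The inner integral is a continuous function of $L$ with compact support, and every wall has a translate on which it is positive. So the $\mu_i$ are locally uniformly bounded, and we may assume that they converge to a nonzero $\Gamma$-invariant Radon measure $\mu$. By construction:
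\begin{itemize}
\item[($*$)] Each $L\in\operatorname{supp}\mu$ is a limit of periodic walls, different from $L$, whose quotient volumes tend to infinity.
\end{itemize}

\begin{lem}\label{lem:div}
Let $V_L$ be continuous vector fields on the walls $L$ in a $\Gamma$-invariant Borel set. Assume that they are uniformly bounded, that they depend equivariantly and measurably on $L$, and that $\dv V_L\geq0$ in the sense of distributions. Then $\dv V_L=0$ for $\mu$-almost every $L$.
\end{lem}

\begin{proof}
Insert $\sum\chi\circ\gamma=1$ and use invariance to get
\[
\int\!\!\int_L\langle\nabla\chi,V_L\rangle\,d\mu
=\int\!\!\int_L\chi\Big\langle\sum_\gamma\nabla(\chi\circ\gamma^{-1}),V_L\Big\rangle\,d\mu=0.
\]
So the integral of $\chi\dv V_L$ vanishes, and the same is true for all translates of $\chi$.
\end{proof}

We recall what we need from \cite[Theorems A and B and Section 1]{HPW}. If $L$ is complete and simply connected and $\dim W(L;q)=k+1\geq2$, then $L=B\times_uF$. Here $F$ is a $k$-dimensional space form, $u\geq0$ vanishes exactly on $\partial B$, and $\Hess_Bu=uq|_B$. Moreover
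\[
W(L;q)=\{uv:v\in W(F;-\tau g_F)\}
\]
for a function $\tau$ on $F$. When $k\geq2$, $\tau$ is the constant curvature of $F$.

We say that a wall has \emph{type $0$} if $q_L=0$. It has \emph{type $k\geq1$} if it is a Riemannian product
\[
L=N\times F\qquad\text{with}\qquad q_L=\kappa\,g_F,\quad\dim F=k,
\]
where either $F=\R$ and $\kappa\geq0$ is a nonzero function on $F$, or $k\geq2$ and $F$ is the hyperbolic space of curvature $-\kappa<0$. This splitting is unique.

In type $0$, $W(L)$ consists of the affine functions on the Euclidean factor. In type $k\geq1$ it consists of the functions on $F$ with $\Hess w=\kappa wg_F$. Indeed, the mixed Hessian of a solution vanishes, so it is the sum of a function on $N$ and one on $F$. The first is constant because $\kappa\not\equiv0$.

\begin{prop}\label{prop:types}
Almost every wall has type $k$ for some $k\geq0$.
\end{prop}

\begin{proof}
By ($*$) and Lemma \ref{lem:secant}, $W(L)\neq0$ on $\operatorname{supp}\mu$. Limits of solutions are solutions. So $W(L)$ varies continuously on each of the Borel sets where its dimension is constant, and the objects below are measurable in $L$.

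Suppose that a nonempty proper closed convex set $K_L\subset L$ is assigned equivariantly to each wall in an invariant Borel set. Applying Lemma \ref{lem:div} to the gradient of the convex function $(1+\dist(\cdot,K_L)^2)^{1/2}$ shows that this Borel set is null.

Since $q_L\geq0$, the function $|w|$ is convex for each $w\in W(L)$. The common zero set of $W(L)$ is thus convex, and hence empty for almost every $L$. For such $L$ we have $L=B\times_uF$ with $u>0$. If $\dim W(L)=1$, we take $F$ to be a point and $u$ a positive solution. The function $u$ is canonical up to scale, because $\nabla\log u(x)$ is the shortest of the vectors $\nabla w(x)$ with $w\in W(L)$ and $w(x)=1$. Its Hessian on $L$ is block diagonal, with
\begin{equation}\label{eq:hessu}
\Hess u|_{TB}=uq_L|_{TB},\qquad\Hess u|_{TF}=\frac{|\nabla u|^2}{u}\,g|_{TF}.
\end{equation}
So $u$ is convex.

We claim that $u$ is constant for almost every $L$. If $u$ has a minimum, this follows by taking $K_L$ to be the minimum set. Otherwise $V_L=\nabla u/|\nabla u|$ is defined everywhere and has nonnegative divergence. By Lemma \ref{lem:div}, for almost every such $L$ the form $\Hess u$ vanishes on $V_L^\perp$. It is semidefinite, so $V_L$ is parallel. By \eqref{eq:hessu}, $F$ is a point. But now $L$ splits off a line with coordinate $t$, we have $u=u(t)$, and $q_L=(u''/u)\,dt^2$. This gives $\dim W(L)\geq2$, a contradiction.

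Thus $L=B\times F$ and $q_L=-\tau g_F$, with $\tau\leq0$.
\end{proof}

An invariant set $\Lambda$ is \emph{hyperbolic of type $k$} if all its walls have type $k\geq1$, and there are $\ell,c_0>0$ such that $\int\kappa\geq c_0$ over every geodesic segment of length $\ell$ in every factor $F$. A limit of splittings is a splitting, so $TF$ varies continuously on such a set.

\begin{cor}\label{cor:cases}
One of the following holds.
\begin{enumerate}
\item[(a)] There is a hyperbolic set $\Lambda$ of type $k\geq2$ that is the support of a nonzero restriction of $\mu$ to an invariant set.
\item[(b)] $\operatorname{supp}\mu$ contains a hyperbolic set of type $1$.
\item[(c)] $\operatorname{supp}\mu$ contains a minimal set whose walls have type $0$.
\end{enumerate}
\end{cor}

\begin{proof}
The walls of a given type $k\geq2$ with $\kappa$ in a compact subinterval of $(0,\infty)$ form a closed set. If one of these sets has positive measure, we get (a).

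Otherwise all walls in $\operatorname{supp}\mu$ have type $0$ or $1$, since this is a closed condition. Choose a minimal subset $\Lambda$. If $q_L$ is not zero on all its walls, then by minimality and compactness there are $\ell,\eps>0$ such that every $\ell$-ball in every $L\in\Lambda$ has a point where $\operatorname{tr}q_L\geq\eps$. As $\kappa$ is a uniformly Lipschitz function on $F$, we get (b).
\end{proof}

\section{Asymptotic Walls}

Let $\Lambda$ be a hyperbolic set and $L=N\times F\in\Lambda$. An \emph{$F$-geodesic} is a unit speed geodesic $c:\R\to L$ tangent to $F$. For another wall $L'$, not necessarily in $\Lambda$, put
\[
f(r)=|s_{L'}|(c(r)),\qquad p(r)=|\nabla s_{L'}-\nu_L|(c(r)).
\]
The function $f$ is convex. By \eqref{eq:riccati}, wherever $f\leq1$ we have
\begin{equation}\label{eq:ode}
|p'|\leq Cf,\qquad(s_{L'}\circ c)''=\big(\kappa+O(f+p)\big)\,s_{L'}\circ c.
\end{equation}
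All constants in this section depend only on $M$ and $\Lambda$.

\begin{lem}\label{lem:decay}
There are $\delta_0,\alpha,C>0$ such that if $f(0)+p(0)\leq\delta_0$ and $f\leq\delta_0$ on $[0,T]$, then
\[
f(r)\leq C\big(f(0)e^{-\alpha r}+f(T)e^{-\alpha(T-r)}\big)\qquad\text{for }0\leq r\leq T.
\]
\end{lem}

\begin{proof}
Suppose first that $f+p\leq\delta'$ on $[0,T]$, with $\delta'$ small. Then $f''\geq\tilde\kappa f$, where $\tilde\kappa\geq0$ has integral at least $c_0/2$ on intervals of length $\ell$. By convexity, $f$ is nondecreasing on $[r,T]$ or nonincreasing on $[0,r]$. In the first case $f'\geq c_0f(r)/2$ beyond $r+\ell$, so
\[
f(r+2\ell)\geq(1+c_0\ell/2)f(r)
\]
provided $r+2\ell\leq T$. Iteration gives the estimate. The second case is symmetric.

The estimate and \eqref{eq:ode} give $f+p\leq C\delta_0$. So for small $\delta_0$ the bound $f+p\leq\delta'$ propagates from $0$ to $T$.
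\end{proof}

We call $L'$ \emph{asymptotic to $L$ along $c$} if $f+p\to0$ as $r\to\infty$. Let $w_c$ be the positive decreasing solution of $w''=\kappa w$ along $c$ with $w_c(0)=1$. The quotient $y_0=-w_c'/w_c$ is bounded, since it solves $y_0'=y_0^2-\kappa$ for all $r$. It is also bounded away from zero, since $-w_c'(r)\geq c_0w_c(r+\ell)$.

\begin{lem}\label{lem:param}
There is $\delta>0$ with the following property. If $L'$ is asymptotic to $L$ along $c$, then the \emph{parameter}
\[
a=\lim_{r\to\infty}\frac{s_{L'}(c(r))}{w_c(r)}
\]
exists, and whenever $|a|w_c(r)\leq\delta$ we have
\begin{equation}\label{eq:param}
s_{L'}(c(r))=aw_c(r)\big(1+O(aw_c(r))\big),\qquad p(r)\leq C|a|w_c(r).
\end{equation}
In particular, $a=0$ only if $L'=L$.

Moreover, $L'$ is asymptotic with the same parameter along every $F$-geodesic $\tilde c$ such that the projections of $c(r)$ and $\tilde c(r)$ to $F$ have distance tending to $0$.
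\end{lem}

\begin{proof}
Assume $L'\neq L$, and consider a half line on which $f+p\leq\delta_0$. Lemma \ref{lem:decay} with $T\to\infty$ gives $f(r')\leq Cf(r)e^{-\alpha(r'-r)}$ for $r'\geq r$. Integrating \eqref{eq:ode} from infinity gives $p\leq Cf$. Hence $f>0$, and $y=-f'/f$ is nonnegative and bounded. The bounded function $z=y-y_0$ satisfies
\[
z'=(y+y_0)z+O(f),
\]
so $|z|\leq Cf$. Since $(\log f/w_c)'=-z$, the limit $a$ exists and \eqref{eq:param} holds on this half line. At the end point of the largest such half line, $f$ is comparable to $\delta_0$, and therefore so is $|a|w_c$. This provides $\delta$.

For the last statement let $r_m\to\infty$. After translating, $L$ and $L'$ converge to some $L^*\in\Lambda$. The points $c(r_m)$ and $\tilde c(r_m)$ converge to points with the same $F$-coordinate. By Lemma \ref{lem:secant}, the normalized functions $s_{L'}-s_L$ converge to some $w\in W(L^*)$. It has the same value at both points, and this value is nonzero because $p\leq Cf$. Hence $s_{L'}(\tilde c(r))/s_{L'}(c(r))\to1$.
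\end{proof}

We take $\delta$ so small that the error terms in \eqref{eq:param} are at most $1/2$.

\begin{cor}\label{cor:parallel}
If $0<|a|\leq\delta$, then $s_{L'}$ is a nonzero constant on the copy of $N$ through $c(0)$. Its projection to $L'$ is a parallel copy of $N$ that does not lie in $L$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:param}, $|s_{L'}|$ is bounded on this copy of $N$, hence constant. The gradient $\nabla s_{L'}$ is transverse to $L$ at $c(0)$, since $p(0)$ is small.
\end{proof}

The next lemma produces asymptotic walls.

\begin{lem}\label{lem:create}
Let $x\in L\in\Lambda$, let $L'_m\to L$, and let $t\neq0$ be sufficiently small. Suppose that $y_m$ lies in the copy of $F$ through $x$ and that $s_{L'_m}(y_m)=t$. Let $c_m$ be the $F$-geodesic that starts at $y_m$ and passes through $x$ at a positive time. After translating, $(L,c_m,L'_m)$ converges to a triple $(L^*,c,L')$ such that $L'$ is asymptotic to $L^*$ along $c$, with parameter $t+O(t^2)$.
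\end{lem}

\begin{proof}
We have $\dist(x,y_m)\to\infty$, and $|s_{L'_m}|\leq|t|$ between $x$ and $y_m$ by convexity. Apply Lemma \ref{lem:decay} starting at $x$, and integrate \eqref{eq:ode} from $x$. This gives
\[
\|L'_m-L\|_{c_m(r)}\leq o(1)+C|t|e^{-\alpha r}
\]
for fixed $r\geq0$. So the limit is asymptotic, with $f\leq|t|$ on $[0,\infty)$. For $|t|<\delta/2$, \eqref{eq:param} now forces first $|a|\leq\delta$ and then $a=t+O(t^2)$.
\end{proof}

\section{Hyperbolic Factors}

\begin{thm}\label{thm:hyp}
In case \textup{(a)} of Corollary \ref{cor:cases}, $M$ has an arithmetic factor.
\end{thm}

We fix $\Lambda$ as in that case. Here $w_c(r)=e^{-\lambda r}$ with $\lambda=\sqrt\kappa$.

\begin{lem}\label{lem:null}
For every $L\in\Lambda$ and every $F$-geodesic $c$ in $L$, the set of walls asymptotic to $L$ along $c$ is $\mu$-null.
\end{lem}

\begin{proof}
The walls with parameter in a bounded interval satisfy $\|L'-L\|_{c(r)}\to0$ uniformly. If they had positive measure, then after translating they would concentrate at a wall of $\Lambda$, which would be an atom of $\mu$. So it suffices to show that $\mu(\{L\})=0$ for $L\in\Lambda$.

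Suppose that $\mu(\{L\})>0$. Then $\Gamma L$ is locally finite, so $L$ is periodic. Let $A$ denote averaging over spheres of radius $R$ in the factor $F$. It preserves integrals over $L/\Gamma_L$. For $w\in W(L)$ and an $F$-geodesic with initial point $x$ and direction $v$,
\[
(w'+\lambda w)(R)=e^{\lambda R}\big(\langle\nabla w(x),v\rangle+\lambda w(x)\big).
\]
As $k\geq2$, the average over $v$ of the logarithm of $|\langle\nabla w(x),v\rangle+\lambda w(x)|$ is at least $\log(|w|+|\nabla w|)(x)-C$. So we can fix $R$ such that
\[
A\log(|w|+|\nabla w|)\geq\log(|w|+|\nabla w|)+2\qquad\text{for }0\neq w\in W(L).
\]

For $L'\neq L$ put $e(x,L')=\|L'-L\|_x$. By Lemma \ref{lem:secant} and compactness of $L/\Gamma_L$, there is $K>1$ such that the following holds wherever $e$ is small: $A\log e\geq\log e+1$, and $e$ changes by at most a factor $K$ within distance $R$. For small $\eps$, the function $\phi=\log^+(\eps/e)$ therefore satisfies
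\[
A\phi-\phi\leq
\begin{cases}
-1&\text{if }e<\eps/K,\\
\log K&\text{if }\eps/K\leq e\leq K\eps,\\
0&\text{if }e>K\eps.
\end{cases}
\]
Let $m_i$ and $m$ be the measures induced by $\vol\times\mu_i$ and $\vol\times\mu$ on the pairs $(x,L')$ modulo $\Gamma_L$. For large $i$ we have $L\notin\Gamma L_i$. So $\phi$ is $m_i$-integrable, and $A\phi-\phi$ has integral zero. Hence
\[
m_i\{e<\eps/K\}\leq\log K\cdot m_i\{\eps/K\leq e\leq K\eps\}.
\]
Letting $i\to\infty$ gives
\[
\vol(L/\Gamma_L)\,\mu(\{L\})\leq\log K\cdot m\{0<e\leq K\eps\}.
\]
The right hand side tends to zero with $\eps$, a contradiction.
\end{proof}

Let $\Omega$ be the space of pairs $(L,c)$ with $L\in\Lambda$ and $c$ an $F$-geodesic. It is compact modulo $\Gamma$. By \eqref{eq:param}, the triples $(L,c,L')$ with $L'\in\Lambda$ asymptotic and $|a|\leq\delta$ form a closed set, on which $a$ is continuous.

\begin{lem}\label{lem:interval}
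There are $(L,c)\in\Omega$ and a sign $\sigma$ such that every $a$ between $0$ and $\sigma\delta$ is the parameter of a wall in $\Lambda$ asymptotic to $L$ along $c$.
\end{lem}

\begin{proof}
Call a subset of $\Omega$ \emph{saturated} if along with $(L,c)$ it contains each $(L,\tilde c)$ with $\dist(c(r),\tilde c(r))\to0$. Let $\Omega_0$ be minimal among the nonempty closed $\Gamma$-invariant saturated sets. By Lemma \ref{lem:param} and minimality, a parameter $a$ with $|a|\leq\delta$ that is realized by a wall of $\Lambda$ at one point of $\Omega_0$ is realized at all of them.

Fix $(L,c)\in\Omega_0$ and put $x=c(0)$. Let $\mathcal H$ be the horosphere through $x$ centered at $c(\infty)$, in the copy of $F$ through $x$. By Lemma \ref{lem:null} there are walls $L'_m\in\Lambda$ that converge to $L$ and are not asymptotic along $c$.

We claim that $s_{L'_m}$ is unbounded on $\mathcal H$ for large $m$. Otherwise it is bounded on the horoball, which is the convex hull of $\mathcal H$. Then $f$ is nonincreasing along $c$, and Lemma \ref{lem:decay} gives $f\to0$ and $p\leq C\|L'_m-L\|_x$. Translating along $c$, we obtain two walls of $\Lambda$ that are $C\|L'_m-L\|_x$-close at a point. They are distinct, since $p\not\to0$. The distance to the second is bounded on an entire copy of $F$ in the first, and so vanishes there. As $m\to\infty$, Lemma \ref{lem:secant} yields a wall $L^*\in\Lambda$ and a nonzero element of $W(L^*)$ that vanishes on a copy of $F$. This is impossible.

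After passing to a subsequence, $\sigma s_{L'_m}$ is unbounded above on $\mathcal H$ for a fixed sign $\sigma$. Since $\mathcal H$ is connected, for each small $t>0$ there are $y_m\in\mathcal H$ with $s_{L'_m}(y_m)=\sigma t$. The direction from $y_m$ to $x$ approaches the inner normal of $\mathcal H$, so the limit in Lemma \ref{lem:create} lies in $\Omega_0$. Thus at $(L,c)$ some parameter $\sigma t+O(t^2)$ is realized for every small $t>0$.

Replacing $c$ by $c(\cdot-r)$ multiplies all parameters by $e^{\lambda r}$. The parameters realized for this geodesic are then $O(e^{-\lambda r})$-dense between $0$ and $\sigma\delta$. Let $r\to\infty$ and translate.
\end{proof}

\begin{lem}\label{lem:unique}
If $L',L''\in\Lambda$ are asymptotic to $L$ along $c$ with the same parameter $a$, then $L'=L''$. Moreover, $L'$ has the same constant $\kappa$ as $L$.
\end{lem}

\begin{proof}
We may assume $a\neq0$. Let $c'$ be a geodesic in $L'$ with $c'(\infty)=c(\infty)$, and let $r_m\to\infty$. After translating, all three walls converge to one wall $L^*$, so their constants $\kappa$ agree. The geodesics $c(r_m+\cdot)$ and $c'(r_m+\cdot)$ converge to parallel geodesics in $L^*$. These have the same projection to the factor $F$ of $L^*$, up to a shift in time. The angle between $c'$ and the factor $F$ of $L'$ is constant, so it is zero. Thus $c'$ is an $F$-geodesic, and $L''$ is asymptotic to $L'$ along it.

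By Lemma \ref{lem:secant} and \eqref{eq:param}, the functions $e^{\lambda r_m}(s_{L'}-s_L)$ and $e^{\lambda r_m}(s_{L''}-s_L)$ subconverge on $X$. The limits restrict to elements of $W(L^*)$ that agree along the limit of $c$. They therefore agree along the limit of $c'$. Hence $s_{L''}(c'(r_m))=o(e^{-\lambda r_m})$. So the parameter of $L''$ with respect to $(L',c')$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
By the last two lemmas and compactness, there is a continuous arc of walls $L^a\in\Lambda$, with $a$ between $0$ and $\sigma\delta$, asymptotic to $L^0=N\times F$. By Corollary \ref{cor:parallel}, each $L^a$ contains a parallel copy of $N$. The flat strips joining it to $N$ are orthogonal to $L^a$, so the copy is tangent to the kernel of $q_{L^a}$. It is therefore a copy of the first factor of $L^a$, and $L^a\subset P(N)$.

The arc sweeps out arbitrarily large balls. Indeed, $s=s_{L^{\sigma\delta}}$ is not constant on $L^0$, so there is $y\in L^0$ with $|s(y)|>3R$. Move from $y$ a distance $R$ normal to $L^0$, to the side where $s_{L^0}$ has the sign opposite to $s(y)$. On the open $R$-ball around this point, $s$ and $s_{L^0}$ have opposite signs. So each point of the ball lies on some $L^a$.

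On this ball the splitting of $P(N)$ gives a parallel distribution of rank $k+1$. Along $L^a$ it is spanned by $TF$ and the normal. It has constant curvature $-\kappa$, by the Gauss and Codazzi equations and $q_{L^a}=\kappa g_F$. Let $R\to\infty$ and translate. We obtain a splitting $X=B\times H^{k+1}$, and a wall in $\Lambda$ whose normal is tangent to $H^{k+1}$.

Next we note that a wall whose normal $(\nu_1,\nu_2)$ has $\nu_2\neq0$ must have $\nu_1=0$. Otherwise consider the tangent vectors
\[
U=(|\nu_2|^2\nu_1,-|\nu_1|^2\nu_2),\qquad V=(0,v),\quad0\neq v\perp\nu_2.
\]
Then $R(U,V)V$ would have a normal component, which contradicts the Codazzi equation. So by ($*$) there are periodic walls of the form $B\times H^k$ in infinitely many $\Gamma$-orbits.

A finite index subgroup $\Gamma'\subset\Gamma$ preserves the splitting. Let $G\subset\Iso(H^{k+1})$ be its projection, which acts cocompactly. The hyperplanes just found have locally finite $G$-orbits. So the identity component of $\overline G$ fixes their normal vectors in $\R^{k+1,1}$. These vectors and their $G$-translates span $\R^{k+1,1}$. Otherwise $G$ would preserve a point at infinity or a proper totally geodesic subspace. The gradient of a Busemann function or of $(1+\dist^2)^{1/2}$ would then give a vector field of positive divergence on the closed manifold $X/\Gamma'$.

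Hence $G$ is a cocompact lattice, and $H^{k+1}/G$ has infinitely many closed totally geodesic hypersurfaces. As $k+1\geq3$, such a lattice is arithmetic by \cite[Theorem 1.1]{BFMS}.
\end{proof}

\section{Product Regions and Closing}

We first give criteria for $\Gamma$ to contain $\Z^2$.

\begin{lem}\label{lem:closing}
The group $\Gamma$ contains $\Z^2$ in each of the following cases.
\begin{enumerate}
\item $X$ is a nontrivial product.
\item The axes of some nontrivial $\gamma\in\Gamma$ cover a flat plane.
\item $X$ contains a product region $N\times S$ where $S$ is not flat.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), $M$ has rank at least two, so it contains a closed flat of dimension at least two \cite{BBS}.

In case (2), the union of the axes is $\R\times Y$ with $Y$ unbounded. The centralizer of $\gamma$ acts cocompactly on it \cite{Ruane}. Its quotient by $\langle\gamma\rangle$ is then an infinite group acting properly and cocompactly on $Y$, so it has an element of infinite order \cite{Swenson}.

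In case (3), we may assume that the region is $P(N)$ and, by (1), that $\partial S\neq\emptyset$. Let $G\subset\Gamma$ be the subgroup that preserves the region and its splitting. Choose an interior point $z\in S$ of negative curvature, and a divergent sequence $y_m\in N\times\{z\}$. Choose $\gamma_m\in\Gamma$ such that, for a subsequence, the points $\gamma_my_m$ and the planes $\gamma_mTS$ at these points converge.

For large $m$ and $m'$, the plane fields $\gamma_mTS$ and $\gamma_{m'}TS$ are parallel and close to each other on a common ball. At $\gamma_my_m$, the curvature endomorphism of the first plane maps the second plane onto the first. It also preserves the second, because that field is parallel. So the planes coincide, and $\gamma_m^{-1}\gamma_{m'}\in G$. Thus infinitely many elements of $G$ move $z$ a bounded distance in $S$.

If a nontrivial element of $G$ acts trivially on $S$, we are in case (2), since $S$ contains a line. Otherwise $G$ is a non-discrete subgroup of the Lie group $\Iso(S)$. The identity component $H$ of its closure preserves a component of $\partial S$. This component is a curve homeomorphic to $\R$, and $H$ acts on it by translations in arc length. The action is faithful, since an orientation preserving isometry of $S$ that fixes two points is trivial. Hence $H\cong\R$, and $G\cap H$ is dense in it. Abelian subgroups of $\Gamma$ are finitely generated \cite[II.7]{BH}, so $G\cap H$ contains $\Z^2$.
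\end{proof}

\begin{thm}\label{thm:one}
In case \textup{(b)} of Corollary \ref{cor:cases}, $X$ contains a product region and $\Gamma$ contains $\Z^2$.
\end{thm}

\begin{proof}
Let $L=N\times\R$ be a wall of the hyperbolic set and $x\in L$. By ($*$) there are walls $L'_m\to L$ different from $L$. Their normalized signed distances subconverge to a nonzero solution of $w''=\kappa w$, which is not constant. So for large $m$, the convex function $|s_{L'_m}|$ is unbounded on the line through $x$.

By Lemma \ref{lem:create} and Corollary \ref{cor:parallel}, there is a wall $L^*=N^*\times\R$ of the hyperbolic set such that $P(N^*)$ has a point outside $L^*$. This is a product region. Its surface factor has curvature $-\kappa\not\equiv0$ along the line, so Lemma \ref{lem:closing}(3) applies.
\end{proof}

\section{Walls of Type Zero}

\begin{thm}\label{thm:zero}
In case \textup{(c)} of Corollary \ref{cor:cases}, $X$ contains a product region and $\Gamma$ contains $\Z^2$.
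\end{thm}

Let $\Lambda$ be the minimal set. Write each $L\in\Lambda$ as $B\times E$, where $E$ is the Euclidean de Rham factor. Limits of parallel fields are parallel. So by minimality $\dim E$ is constant on $\Lambda$, and $TE$ varies continuously. Again by minimality, either $\Lambda$ is the orbit of a periodic wall, or no wall of $\Lambda$ is periodic or isolated in $\Lambda$.

\subsection{Non-periodic walls}
We distinguish three cases.

\smallskip
\textsc{Case A.} \emph{There are distinct walls $L'_m,L''_m\in\Lambda$ that meet at points $x_m$ with $\|L''_m-L'_m\|_{x_m}\to0$.}

After translating, both converge to $L\in\Lambda$. Lemma \ref{lem:secant} gives a nonzero affine function $w$ on $E$ that vanishes at the limit of $x_m$. The unit normals of $N_m=L'_m\cap L''_m$ inside $L'_m$ and inside $L''_m$ both tend to $\pm\nabla w/|\nabla w|$. For large $m$ they therefore have nonzero components in the Euclidean factors of these walls. By Lemma \ref{lem:euclid}, both walls split as $N_m\times\R$.

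So $P(N_m)$ is a product region whose surface factor contains two crossing lines. If this surface is flat, it is a plane and $X$ is a product. In either case Lemma \ref{lem:closing} applies.

\smallskip
From now on we assume that Case A does not occur. Suppose that distinct walls $L'_m,L''_m\in\Lambda$ converge to $L$ and that $x_m\to x\in L$. Then the affine function from Lemma \ref{lem:secant} is constant. Otherwise it would change sign, and the two walls would cross as in Case A. Consequently
\begin{equation}\label{eq:order}
|\nabla s_{L''_m}-\nabla s_{L'_m}|(x_m)=o\big(|s_{L''_m}-s_{L'_m}|(x_m)\big).
\end{equation}
By compactness there is a small $\delta>0$ with the following property. Whenever $x\in L\in\Lambda$ and two walls of $\Lambda$ are within $3\delta$ of $L$ at $x$, the gradients of their signed distances differ at $x$ by at most half as much as the values do. Put
\[
T_x=\{L'\in\Lambda:\|L'-L\|_x\leq3\delta,\ |s_{L'}(x)|\leq\delta\}.
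\]
The map $L'\mapsto s_{L'}(x)$ embeds $T_x$ in $\R$, and so orders it. A wall in $T_x$ is in fact within $3\delta/2$ of $L$ at $x$. Therefore membership in $T_x$ and the order are preserved as $x$ moves in $L$, as long as $|s_{L'}(x)|\leq\delta$.

\smallskip
\textsc{Case B.} \emph{The image of some $T_x$ contains an interval.}

Then there is an arc of distinct walls $L^t\in\Lambda$, $0\leq t\leq1$, such that the open set
\[
U=\{y\in L^0:\|L^t-L^0\|_y<\delta\text{ for all }t\}
\]
is nonempty. For $y\in U$, consider the geodesic segment normal to $L^0$ from $y$ to $L^1$. Each point $z$ on it lies on exactly one $L^t$. Let $\nu(z)$ be the normal of that wall.

If $z'\in L^{t'}$ tends to $z$ along the segment, then \eqref{eq:order} gives
\[
|\nabla s_{L^{t'}}(z)-\nu(z)|=o(\dist(z,z')).
\]
By \eqref{eq:riccati}, $\nabla s_{L^{t'}}(z)$ differs from the parallel translate of $\nu(z')$ by $O(\dist(z,z')^2)$. So $\nu$ is parallel along the segment, and the segment meets every $L^t$ orthogonally.

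Thus $\nabla s_{L^t}=\nu_{L^0}$ on $U$, and $\|L^t-L^0\|$ is locally constant there. Hence $U=L^0$, and all the $L^t$ are parallel. By the ordering, $L^{1/2}$ has a neighborhood in $\Lambda$ that consists of parallel walls filling a two-sided collar. This property is open and invariant, so it holds for every wall of $\Lambda$. It follows that $X=L^0\times\R$.

If $L^0$ had no Euclidean factor, then by Lemma \ref{lem:euclid} all nearby walls would have the form $L^0\times\{t\}$. They would all have the same stabilizer, namely the kernel of the action of $\Gamma$ on $\R$. This contradicts ($*$). So $X=N\times\R^2$, and Lemma \ref{lem:closing}(1) applies.

\smallskip
\textsc{Case C.} \emph{No image of a set $T_x$ contains an interval.}

Call a pair $(L,L')$ of walls in $\Lambda$ \emph{adjacent at $x\in L$} if $L'\in T_x$, $s_{L'}(x)<0$, and no wall in $T_x$ lies strictly between $L$ and $L'$. Write $d=|s_{L'}|$ on $L$. The pair is then adjacent at every point of the convex set $D=\{d\leq\delta\}$, and $d>0$ there. As $\Lambda$ has no isolated walls, there are adjacent pairs with arbitrarily small $d(x)$.

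For $\eps>0$, the triples $(L,L',x)$ that are adjacent at $x$ with $\eps\leq d(x)\leq\delta$ form a compact set modulo $\Gamma$. Two nearby triples in this set have the same walls, since otherwise a wall of one pair would lie between the walls of the other. This has two consequences.
\begin{itemize}
\item The stabilizer $G$ of an adjacent pair acts cocompactly on $\{\eps\leq d\leq\delta\}$. In particular $d$ is unbounded, because $L$ is not periodic.
\item There are only finitely many $\Gamma$-orbits of adjacent pairs, since each has a point where $d=\delta$.
\end{itemize}
Hence some adjacent pair has $\inf d=0$. We fix it.

The convex sets $\{d\leq\eps\}$ are $G$-invariant and leave every compact set as $\eps\to0$. Their normalized distance functions subconverge to a $G$-invariant Busemann function $\beta$ on $L$, see \cite[\S3]{BGS}. The function $d$ is nonincreasing along rays towards the center $\xi$ of $\beta$.

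By cocompactness, $|\beta|\leq C$ on $\partial D$. The sets $\{\beta<-C\}$ and $\{\beta>C\}$ are connected and miss $\partial D$. The first meets $D$, so it lies in $D$. The second cannot also lie in $D$, since $d$ is unbounded, so it is disjoint from $D$. Thus every line through $\xi$ meets $\partial D$ in $\{|\beta|\leq C\}$, and $G$ acts cocompactly on the horospheres of $\beta$.

The divergence theorem now gives
\[
\int_{\{\beta\leq0\}/G}\Delta\beta\leq\operatorname{area}\big(\{\beta=0\}/G\big)<\infty.
\]
Balls of a fixed radius project to $L/G$ with bounded multiplicity. So the integral of $\Delta\beta$ over such a ball tends to zero as its center moves along a ray to $\xi$. After translating, $\beta$ converges modulo constants to a convex harmonic function, that is, an affine function, on a wall of $\Lambda$. By continuity of $TE$, the angle between the ray and $E$ tends to zero. This angle is constant, so the ray is tangent to $E$.

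Therefore $L=N\times\R$, and the horospheres are the copies of $N$. On a copy contained in $D$, the function $d$ is a positive constant. Its projection to $L'$ is a parallel copy of $N$ outside $L$, so $P(N)$ is a product region. Finally $G$ acts cocompactly on $N$ and trivially on $\R$, so Lemma \ref{lem:closing}(2) applies.

\subsection{Periodic walls}
Now let $L=B\times E\in\Lambda$ be periodic and put $G=\Gamma_L$. By Eberlein's theorem \cite{Eberlein}, the elements of $G$ that are translations along $E$ form a lattice in $E$. The image of $G$ in $\Iso(E)$ normalizes this lattice, so it is virtually abelian. Let $G_0$ be the kernel of the action on $E$, and let $G_1=[G_0,G_0]$. Then $G/G_1$ is amenable.

Fix $b_0\in B$ and let $B_R\subset B$ be the ball of radius $R$ around it.

\begin{lem}\label{lem:convexsets}
For each $R$ there is a finite set $A\subset G_1$ such that every nonempty convex $A$-invariant subset of $B$ contains $B_R$.
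\end{lem}

\begin{proof}
We may assume that $B$ is not a point. Suppose that $G_1$ has fixed points on the ideal boundary of $B$. They form a compact set on which $G/G_1$ acts, so this set carries a $G$-invariant probability measure. Averaging the gradients of the Busemann functions gives a vector field on $L/G$ with nonnegative divergence. The divergence must vanish, so some Busemann function on $B$ is affine. This is impossible, as $B$ has no Euclidean factor.

By compactness, some finite set $A_0\subset G_1$ has no common fixed point at infinity. The maximum of its displacement functions is then proper on $B$. Projection onto an invariant closed convex set does not increase displacement. So there is $r$ such that every nonempty closed convex $A_0$-invariant set comes within $r$ of $b_0$.

If such a set $K$ is $G_1$-invariant, then so are its $G$-translates. Hence $K$ comes within $r$ of every point of $Gb_0$. Its distance function is bounded, and $K=B$.

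Suppose that the lemma fails for closed sets. Then there are nonempty closed convex sets $K_m\not\supset B_R$ invariant under finite sets that exhaust $G_1$. Their distance functions subconverge to the distance from a $G_1$-invariant convex set, that is, to zero. But each of them grows with slope one along a ray starting in $B_R$, a contradiction. For general convex sets, use the fact that a convex set contains the interior of its closure.
\end{proof}

Let $L'_m\to L$ be the periodic walls given by ($*$). Write $s_m=s_{L'_m}$ and fix $x_0\in L$. After passing to a subsequence, $s_m/\|L'_m-L\|_{x_0}$ converges on $L$ to a nonzero affine function $w$ on $E$.

\begin{lem}\label{lem:thurston}
Each element of $G_0$ preserves $L'_m$ for all large $m$.
\end{lem}

\begin{proof}
Take $A$ from Lemma \ref{lem:convexsets} with $R=1$. Let $H\subset G_0$ be a finitely generated group that contains the given element and satisfies $A\subset[H,H]$. Let $\eps_m$ be the maximum of $\|\gamma^{-1}L'_m-L'_m\|_{x_0}$ over the generators $\gamma$ of $H$, and suppose that $\eps_m>0$ along a subsequence.

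By Lemma \ref{lem:secant} we may assume that
\[
\frac{s_m\circ\gamma-s_m}{\eps_m}\longrightarrow h(\gamma)\in W(L)
\]
on $L$. This holds first for the generators, and then for all $\gamma\in H$. As $G_0$ acts trivially on $W(L)$, the map $h$ is a nonzero homomorphism. In particular it vanishes on $A$.

Choose $\gamma_0\in H$ and $t\in E$ with $w(t)\neq0$ and $h(\gamma_0)(t)\neq0$. On each compact subset of $B\times\{t\}$, the function $s_m$ eventually has the sign of $w(t)$. So the function
\[
\phi(b)=\limsup_{m\to\infty}\frac{|s_m|(b,t)-|s_m|(b_0,t)}{\eps_m}\in[-\infty,\infty]
\]
satisfies $\phi\circ\gamma=\phi+\operatorname{sign}(w(t))\,h(\gamma)(t)$. Its sublevel sets are convex. The set $\{\phi<0\}$ is therefore convex and $A$-invariant, and it contains $\gamma_0b_0$ or $\gamma_0^{-1}b_0$. It does not contain $b_0$, which contradicts the choice of $A$.
\end{proof}

\begin{lem}\label{lem:saturate}
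For all large $m$, the wall $L'_m$ contains a parallel copy of $B$.
\end{lem}

\begin{proof}
We may assume that $B$ is not a point. Choose a closed ball $U\subset E$ on which $w\neq0$, and a radius $R$, so large that the interior of $B_R\times U$ contains a compact set that projects onto $L/G$. Let $A$ be given by Lemma \ref{lem:convexsets}. Then every convex $A$-invariant function on a nonempty convex $A$-invariant subset of $B$ is constant and minimal on $B_R$.

For large $m$, the wall $L'_m$ is $A$-invariant by Lemma \ref{lem:thurston}. It is also close to $L$ along $B_R\times U$, and lies there on a fixed side of $L$. Fix one such $m$. The intersection $K$ of the minimum sets of the functions $|s_m|(\cdot,t)$, $t\in U$, is convex and $A$-invariant, and contains $B_R$.

Let $\Psi(b,t,\tau)$, $0\leq\tau\leq1$, parametrize the segment from $(b,t)$ to its nearest point on $L'_m$. For fixed $(t,\tau)$, the map $\Psi(\cdot,t,\tau)$ is an $A$-equivariant totally geodesic isometric embedding of $K$. The distance between two of these maps is a convex $A$-invariant function on $K$, so it is constant on $B_R$. Thus the Jacobi fields obtained by varying $(t,\tau)$ have constant length along geodesics of $B_R$. Since $\sec\leq0$, they are parallel.

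The map $\Psi$ is a diffeomorphism from $B_R\times U\times[0,1]$ onto a one-sided neighborhood of $B_R\times U$, and we have just shown that $\Psi_*TB$ is a parallel distribution there. Consequently, for all small $\tau$ of the appropriate sign, the differential of
\[
b\longmapsto\exp\big(\tau\nu_L(b,t)\big)
\]
is isometric at the points of our compact set. By $G$-invariance it is isometric everywhere. The projection to $L$ is a $1$-Lipschitz left inverse, so these maps preserve distances. Their images are parallel copies of $B$. Hence $P(B)$ contains a one-sided collar of $L$.

Now let $m'$ be large and $x=(b_0,t)$ with $t\in U$. The point $z\in L'_{m'}$ nearest to $x$ lies in this collar. As $s_{m'}$ is constant on $B_R\times\{t\}$, the segment from $x$ to $z$ is orthogonal to $B$. It lies in the product $P(B)$, so the copy of $B$ through $z$ is tangent to $L'_{m'}$. It is therefore contained in $L'_{m'}$.
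\end{proof}

We can now finish the proof of Theorem \ref{thm:zero}. For large $m$, Lemma \ref{lem:saturate} shows that $|s_m|$ is bounded on each copy of $B$ in $L$. So on $L$ it is a convex function of $t\in E$ alone. It is not constant. Otherwise $L'_m$ would be parallel to $L$, hence $G$-invariant with quotient volume at most $\vol(L/G)$, contrary to ($*$). In particular $\dim E\geq1$. The axes of a nontrivial translation in $G$ cover $L$, so $\Gamma$ contains $\Z^2$ by Lemma \ref{lem:closing}(2).

Let $t_m\in E$ be a point nearest to $0$ where $|s_m|=1$. Then $|t_m|\to\infty$, and $|s_m|\leq1$ on the ball of radius $|t_m|$. Translate $t_m$ into a bounded set by the lattice in $G$ and pass to a limit. We obtain a wall $L'$ such that $|s_{L'}|\leq1$ on $B\times E^+$, where $E^+$ is a half space, with equality at a boundary point.

Then $|s_{L'}|=1$ on $N=B\times\partial E^+$, so $L'$ contains a parallel copy of $N$. If this copy lay in $L$, then $L'$ would meet $L$ orthogonally along it, and $|s_{L'}|$ would be unbounded on $B\times E^+$. So it lies outside $L=N\times\R$, and $P(N)$ is a product region. \qed

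\section{Proof of Theorems A, B and C}

\begin{proof}[Proof of Theorem A]
Lift the hypersurfaces to periodic walls. By Lemma \ref{lem:volume}, their quotient volumes are unbounded, so the construction of Section 2 applies. In case (a) of Corollary \ref{cor:cases}, Theorem \ref{thm:hyp} gives conclusion (1). In cases (b) and (c), Theorems \ref{thm:one} and \ref{thm:zero} give conclusion (2).
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that there are infinitely many parallel classes. Conclusion (2) of Theorem A is excluded, so $X=B\times H^k$ as in (1). By Lemma \ref{lem:closing}(1), $B$ is a point. Thus $M$ has constant negative curvature and $\Gamma$ is arithmetic.
\end{proof}

\begin{proof}[Proof of Theorem C]
Two distinct parallel walls bound a product $L\times[0,d]$. So under our hypothesis distinct closed totally geodesic hypersurfaces are not parallel. If there are infinitely many, Theorem A applies. A product region is excluded, and so is a factor $B$ of positive dimension.
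\end{proof}

\begin{thebibliography}{BFMS}

\bibitem[AB]{AB} S.~Adams and W.~Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998), 183--195.

\bibitem[BFMS]{BFMS} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021), 837--861.

\bibitem[BBS]{BBS} W.~Ballmann, M.~Brin and R.~Spatzier, \emph{Structure of manifolds of nonpositive curvature. II}, Ann. of Math. 122 (1985), 205--235.

\bibitem[BGS]{BGS} W.~Ballmann, M.~Gromov and V.~Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CM]{CM} P.-E.~Caprace and N.~Monod, \emph{Isometry groups of non-positively curved spaces: structure theory}, J. Topol. 2 (2009), 661--700.

\bibitem[Eb]{Eberlein} P.~Eberlein, \emph{Euclidean de Rham factor of a lattice of nonpositive curvature}, J. Differential Geom. 18 (1983), 209--220.

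\bibitem[EM]{EM} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004, 431--444.

\bibitem[FFL]{FFL} S.~Filip, D.~Fisher and B.~Lowe, \emph{Finiteness of totally geodesic hypersurfaces}, arXiv:2408.03430.

\bibitem[Gr]{Gromov} M.~Gromov, \emph{Manifolds of negative curvature}, J. Differential Geom. 13 (1978), 223--230.

\bibitem[HPW]{HPW} C.~He, P.~Petersen and W.~Wylie, \emph{Warped product rigidity}, Asian J. Math. 19 (2015), 135--170.

\bibitem[LS]{LS} B.~Leeb and P.~Scott, \emph{A geometric characteristic splitting in all dimensions}, Comment. Math. Helv. 75 (2000), 201--215.

\bibitem[Ma]{Margulis} G.~Margulis, \emph{Discrete subgroups and ergodic theory}, in Number theory, trace formulas and discrete groups, Academic Press, 1989, 377--398.

\bibitem[MM]{MM} G.~Margulis and A.~Mohammadi, \emph{Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces}, arXiv:1902.07267.

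\bibitem[Ru]{Ruane} K.~Ruane, \emph{Dynamics of the action of a CAT(0) group on the boundary}, Geom. Dedicata 84 (2001), 81--99.

\bibitem[Sc]{Schroeder} V.~Schroeder, \emph{Codimension one tori in manifolds of nonpositive curvature}, Geom. Dedicata 33 (1990), 251--263.

\bibitem[Sw]{Swenson} E.~Swenson, \emph{A cut point theorem for CAT(0) groups}, J. Differential Geom. 53 (1999), 327--358.

\bibitem[Th]{Thurston} W.~Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974), 347--352.

\bibitem[Ze]{Zeghib} A.~Zeghib, \emph{Laminations et hypersurfaces g\'eod\'esiques des vari\'et\'es hyperboliques}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991), 171--188.

\end{thebibliography}

\end{document}
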